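\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}

\begin{document}
\title[Singularities of pluriclosed flow]{Singularities of pluriclosed flow and generalized K\"ahler geometry.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when and where the pluriclosed flow degenerates on an arbitrary compact complex manifold. At a finite singular time, the points near which the metric is not bounded below form a non-empty analytic set, which is the union of the rational curves whose area tends to zero. This proves the existence conjecture of Streets and Tian in every dimension. We also obtain the exact existence time of the generalized K\"ahler--Ricci flow, and the ampleness of the canonical bundle of hyperbolic pluriclosed manifolds.
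\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction.}

This paper is about the evolution equation by which one hopes to find canonical metrics in generalized geometry. Generalized complex and generalized K\"ahler structures \cite{hitchin, gualtieri} can be constructed by reduction \cite{bcg}, and pure spinors allow one to follow the Calabi--Yau condition through a reduction or a T-duality \cite{drummond}. These constructions do not single out a metric. The tool proposed for that purpose is the generalized K\"ahler--Ricci flow of J. Streets and G. Tian \cite{st_gk}. It is a special case of their pluriclosed flow \cite{st_pcf}, which extends the K\"ahler--Ricci flow to Hermitian metrics with $\partial\db\omega=0$. Our goal is to find when and where this flow degenerates, with no hypothesis on the manifold or on the initial metric.

The set-up is a compact complex manifold $M$ of dimension $n$ with a pluriclosed metric $\omega_0$. Along the flow, the Aeppli class of the metric is $[\omega_0]-2\pi t\,c_1(M)$. Hence the maximal existence time $T$ is at most the time $T^*$ at which this class ceases to contain a metric. Streets and Tian \cite{st_reg} conjectured that $T=T^*$. For K\"ahler initial data this is a theorem of G. Tian and Z. Zhang \cite{tian_zhang}, and the singular set was described by T. Collins and V. Tosatti \cite{ct}. For other data the conjecture has been verified on special backgrounds. These include manifolds of non-positive bisectional curvature \cite{streets_bi}, Bismut flat manifolds \cite{gjs, bismut_flat}, certain quotients of Lie groups and torus bundles \cite{fsv}, and K\"ahler Calabi--Yau manifolds \cite{afsu, streets_k}.

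Suppose that $T<\infty$, and let $Z$ be the set of points near which $\omega_t$ is not bounded below as $t\to T$. Our main result, Theorem \ref{main}, says that $Z$ is a non-empty analytic set and that
\begin{equation}\label{intro_eq}
Z=\bigcup\Big\{\,C \text{ rational curve}\ \Big|\ \lim_{t\to T}\int_C\omega_t=0,\ \ 1\le c_1(M)\cdot C\le n+1\Big\}.
\end{equation}
The conjecture of Streets and Tian follows in a sharper form (see Corollary \ref{conj}): for every initial metric,
\begin{equation}\label{intro_eq2}
T=T^*=\inf\Big\{\frac{\int_C\omega_0}{2\pi\,c_1(M)\cdot C}\ \Big|\ C\text{ rational curve},\ c_1(M)\cdot C>0\Big\}.
\end{equation}
On a generalized K\"ahler manifold, the same number is the existence time of the generalized K\"ahler--Ricci flow, and it can be computed from either of the two complex structures (Theorem \ref{gk}). In particular, that flow exists for all time in the generalized Calabi--Yau case, and more generally whenever the two pure spinor line bundles have vanishing real Chern classes. We also show that a compact pluriclosed manifold without entire curves has ample canonical bundle (Theorem \ref{hyperbolic}).

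The pluriclosed flow has no scalar potential, so the usual proof of the K\"ahler case is not available. We apply the maximum principle to the area of holomorphic discs instead. Along a disc we choose a holomorphic frame of $TM$ which is unitary on the boundary. The sum of the second variations of the area in these $n$ directions is exactly the time derivative of the area (Proposition \ref{heat}), so the area solves a heat equation on the space of discs. Two barriers are then used. The first shows that the least area of a large disc decreases at speed at most $n+1$. The second turns a lower bound for the area of large discs into a lower bound for the metric. The technical point is to have extremal discs which are regular up to the boundary, and we get this by comparing a disc with its own dilations.

Several ingredients come from earlier work. The constant $n+1$, and the use of deformations with a fixed point, go back to S. Mori \cite{mori}. Holomorphic sections were used in the second variation of energy by Y.-T. Siu and S.-T. Yau \cite{siu_yau}, and extremal discs by L. Lempert \cite{lempert}. Minimal discs were followed along the Ricci flow by R. Hamilton \cite{hamilton} and G. Perelman \cite{perelman}. For K\"ahler metrics, the existence of a rational curve at the threshold belongs to the cone theorem (see \cite{cao_horing, ou}). The thought that extremal discs should detect the Ricci form was prompted by the recent solution \cite{openai} of Kobayashi's ampleness conjecture for K\"ahler manifolds. We know that work only through its abstract, and the K\"ahler case of our \S 2 may overlap with it.

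Section 1 collects what we use about the flow and about holomorphic curves. In Section 2 we compute the second variation of the area. Section 3 contains the two barriers and the proof of the main theorem. The applications to generalized K\"ahler manifolds and to hyperbolic manifolds are in \S 4.1 and \S 4.2.

\paragraph{NOTATION.}
Manifolds are connected, $TM$ is the holomorphic tangent bundle and $c_1=c_1(M)$. We write $\omega=i\,g_{j\bar k}\,dz^j\wedge d\bar z^k$ and $|X|^2_g=g_{j\bar k}X^j\overline{X^k}$. The open unit disc is $\D$, and $\mathrm M_r[f]$ is the mean of $f$ over the circle $|z|=r$. A \emph{rational curve} is the image of a non-constant holomorphic map $\PP^1\to M$.

\section{Preliminaries.}

\subsection{Pluriclosed flow.}
Let $M$ be a compact complex manifold of dimension $n$. A Hermitian metric is \emph{pluriclosed} if $\partial\db\omega=0$. Its torsion and the trace of its torsion are
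$$
\tau_{jk\bar l}=\partial_jg_{k\bar l}-\partial_kg_{j\bar l},\qquad \theta_j=g^{p\bar q}\,\tau_{jp\bar q}.
$$
The \emph{pluriclosed flow} is the equation
\begin{equation}\label{flow}
\partial_tg_{j\bar k}=\partial_j\partial_{\bar k}\log\det g-\partial_{\bar k}\theta_j-\partial_j\overline{\theta_k}.
\end{equation}
The right hand side is minus the $(1,1)$-part of the Bismut Ricci form. By \cite{st_pcf}, a pluriclosed metric $\omega_0$ is the initial value of a unique maximal solution $\omega_t$, $t\in[0,T)$, and each $\omega_t$ is pluriclosed. We fix such a solution for the rest of the paper.

The real Aeppli group $H^{1,1}_A(M,\R)$ is the space of $\partial\db$-closed real $(1,1)$-forms modulo the forms $\db\alpha+\partial\bar\alpha$, with $\alpha$ of type $(1,0)$. By \eqref{flow}, $[\omega_t]=[\omega_0]-2\pi t\,c_1$ in this group. Therefore
$$
T\le T^*:=\sup\{t\ge0\ |\ [\omega_0]-2\pi t\,c_1\text{ contains a pluriclosed metric}\}.
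$$
The classes containing a metric form a convex cone, so $[\omega_0]-2\pi t\,c_1$ contains one for every $t\in[0,T^*)$. By Stokes' theorem, the normalized area of a compact curve $C$ is
\begin{equation}\label{affine}
a_t(C):=\frac1{2\pi}\int_C\omega_t=a_0(C)-t\,c_1\cdot C.
\end{equation}
If $T<\infty$, we use the last expression to define $a_T(C)$. Note that $a_T(C)\ge0$.

The following consequence of the known regularity theory reduces the existence problem to a lower bound for the metric.

\begin{prop}[\cite{js, gjs}]\label{continue}
If $T<\infty$, there is no $\delta>0$ such that $g_t\ge\delta g_0$ on $M\times[0,T)$.
\end{prop}

\begin{proof}
We quote two results from \cite{js} and \cite[\S5]{gjs}. The solution determines Hermitian metrics $G_t$ on a fixed holomorphic vector bundle, the holomorphic Courant algebroid of $\omega_0$. They have $\det G_t=\det G_0$ and satisfy the Schwarz inequality
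$$
(\partial_t-g^{j\bar k}\partial_j\partial_{\bar k})\tr_{G_t}G_0\le A\,(\tr_{g_t}g_0)\,\tr_{G_t}G_0,
$$
where $A$ depends only on the initial data. Moreover, if $G_t$ is uniformly equivalent to $G_0$ on $[0,T)$, then $g_t$ is uniformly equivalent to $g_0$ and is bounded in every $C^k$ norm.

Suppose $g_t\ge\delta g_0$. The maximum principle bounds $\tr_{G_t}G_0$ on $[0,T)$, and the determinant then gives uniform equivalence. So $g_t$ converges smoothly as $t\to T$ and the solution extends, which contradicts maximality.
\end{proof}

\subsection{Holomorphic discs.}
By a \emph{disc} we mean a holomorphic map $u:\D\to M$ of finite area. Its \emph{centre} is $u(0)$, and we regard $u'(0)$ as a point of $TM$. Its normalized area at time $t$ is
$$
S_t(u)=\frac1{2\pi}\int_\D u^*\omega_t=\frac1\pi\int_\D|u'|^2_{g_t}\,dA.
$$
We shall use the mean value inequality and Gromov's compactness theorem in the following forms (see \cite{ms, is}). They require bounds on the area, but not that $\omega_t$ be closed.

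\begin{itemize}
\item[(D1)] For each $t<T$ there are $\epsilon,A>0$ such that $|u'(0)|^2_{g_t}\le A\,S_t(u)$ for every disc with $S_t(u)<\epsilon$.
\item[(D2)] Let $t_k\to t<T$, and let $u_k$ be discs with $u_k(0)\to y$ and $S_{t_k}(u_k)\to A<\infty$. After passing to a subsequence, one of two things happens. Either there is a disc $u$ with $u_k'(0)\to u'(0)$ and $S_t(u)\le A$, or there is a rational curve $C$ through $y$ with $a_t(C)\le A$.
\item[(D3)] Let $C_k$ be rational curves of bounded area, and let $x_k\in C_k$ converge to $x$. A subsequence converges, as currents, to a sum of rational curves with positive integer multiplicities, and one of these curves contains $x$.
\end{itemize}
The second alternative in (D2) is the case in which $0$ is a bubbling point. Then $y$ lies on the bubble tree at $0$.

\section{Variations of discs.}

In this section the time $t<T$ is fixed, and we write $g=g_t$ and $S=S_t$.

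\subsection{Regular discs.}
For a disc $u$ and $0<r<1$, put $u_r(z)=u(rz)$.

\begin{dfn}
A disc $u$ is \emph{regular} if $S(u)-S(u_r)=O(1-r)$ as $r\to1$. In this case we set
$$
L(u)=\liminf_{r\to1}\frac{S(u)-S(u_r)}{1-r^2}.
$$
\end{dfn}

Let $\W$ be the space of holomorphic functions on $\D$ whose derivative lies in the Hardy space $H^2$. These functions are continuous on $\overline\D$, and their boundary values lie in the Sobolev space $W^{1,2}(\partial\D)$.

\begin{lem}\label{chart}
A regular disc $u$ extends continuously to $\overline\D$, and can be written as $u(z)=\Psi(z,\tilde u(z))$ with $\tilde u\in\W^n$. Here $\Psi$ is a holomorphic map to $M$, defined on a neighbourhood in $\C\times\C^n$ of the graph of $\tilde u|_{\overline\D}$, and locally biholomorphic in the second variable.
\end{lem}

\begin{proof}
The disc of radius $(1-|z|)/2$ about $z$ has image of area $O(1-|z|)$. So (D1) gives $|u'(z)|=O((1-|z|)^{-1/2})$, and $u$ is H\"older continuous up to the boundary.

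By a theorem of F. Forstneri\v c \cite[Theorem 1.2]{forstneric}, the graph of a continuous map $\overline\D\to M$ which is holomorphic on $\D$ has a neighbourhood in $\C\times M$ that is fibrewise biholomorphic to an open subset of a holomorphic vector bundle over a neighbourhood of $\overline\D$. This bundle is trivial over a slightly larger disc. We obtain $\Psi$ and $\tilde u$, with $\tilde u$ continuous on $\overline\D$ and holomorphic on $\D$.

Since $|\tilde u'|$ is bounded by a constant multiple of $1+|u'|$, the integral of $|\tilde u'|^2$ over $\{r<|z|<1\}$ is $O(1-r)$. The means $\mathrm M_r[|\tilde u'|^2]$ increase with $r$, so they are bounded. Hence $\tilde u\in\W^n$.
\end{proof}

Fix $\Psi$, and use its derivative in the second variable to identify $u^*TM$ with $\overline\D\times\C^n$. A section $W\in\W^n$ then defines discs
\begin{equation}\label{variation}
u^s(z)=\Psi\big(z,\tilde u(z)+sW(z)\big),\qquad s\in\C\text{ small}.
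\end{equation}
The map $s\mapsto(u^s)'(0)$ is a holomorphic curve in $TM$, and its base point has velocity $W(0)$. If $W$ is replaced by $zW$, the centre is fixed and $(u^s)'(0)=u'(0)+sW(0)$. If $W$ is replaced by $z^2W$, then $(u^s)'(0)=u'(0)$.

The next lemma is the factorization theorem of Wiener and Masani \cite{wm}. We include a proof in the regularity class that we need.

\begin{lem}\label{frame}
Let $u$ be a regular disc. There are sections $V_1,\dots,V_n\in\W^n$ which form a basis of $u^*TM$ at every point of $\overline\D$ and are $g$-orthonormal on $\partial\D$. For any such frame, if $u'(0)=\sum_ic_iV_i(0)$, then
\begin{equation}\label{length}
\sum_i|c_i|^2\le L(u).
\end{equation}
\end{lem}

\begin{proof}
On $\partial\D$, write $|W|^2_g=W^*hW$. The matrix $h$ is positive definite and of class $W^{1,2}$. Let $P$ be the projection of $L^2(\partial\D)$ onto the non-negative Fourier modes. The operator $X\mapsto P(hX)$ is coercive on matrices with entries in $H^2$, so there is such a matrix $X$ with $P(hX)=\mathrm{Id}$.

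Both $hX$ and $X^*$ have only non-positive modes. So the Hermitian matrix $X^*hX$ is constant. It is positive definite, because $Xc\ne0$ in $L^2$ for each non-zero $c\in\C^n$. In particular $X$ is bounded. Put $V=X(X^*hX)^{-1/2}$. Then $V^*hV=\mathrm{Id}$ on $\partial\D$. The inverse $V^{-1}=V^*h$ is bounded and has only non-negative modes, so it extends to a bounded holomorphic inverse of $V$ on $\D$.

Let a subscript $\sigma$ denote rotation by the angle $\sigma$. Then
$$
P\big(h(X_\sigma-X)\big)=-P\big((h_\sigma-h)X_\sigma\big).
$$
Coercivity and the boundedness of $X$ give $\|X_\sigma-X\|_{L^2}=O(\sigma)$. Thus $V$ has entries in $\W$, and its columns are the required frame.

Finally, write $u'=\sum_ic_i(z)V_i$. The $c_i$ are holomorphic, and $\sum_i|c_i|^2=(1+o(1))|u'|^2_g$ uniformly as $|z|\to1$. Inequality \eqref{length} is the sub-mean value inequality for $\sum_i|c_i|^2$ on the annuli $\{r<|z|<1\}$.
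\end{proof}

We call $V_1,\dots,V_n$ a \emph{boundary unitary frame}. Multiplying it by a constant unitary matrix gives another one.

\subsection{The second variation.}
Let $u$ be regular and $W\in\W^n$. The function $|(u^s)'|^2_g$ and its derivatives in $s$ are dominated by constant multiples of the integrable function $1+|\tilde u'|^2+|W'|^2$. So $S(u^s)$ is smooth in $s$, and we define
$$
\HH(W)=\partial_s\partial_{\bar s}S(u^s)\big|_{s=0}.
$$

\begin{prop}\label{heat}
Let $u$ be a regular disc and $V_1,\dots,V_n$ a boundary unitary frame. Then
\begin{equation}\label{shift}
\HH(z^kV_i)=\HH(V_i)+k\qquad(k=1,2),
\end{equation}
and
\begin{equation}\label{heat_eq}
\sum_{i=1}^n\HH(V_i)=\partial_tS_t(u).
\end{equation}
\end{prop}

\begin{proof}
Pull $\omega$ back by the holomorphic map $(z,s)\mapsto u^s(z)$, and denote the components of the result by $\gamma_{z\bar z},\gamma_{z\bar s},\gamma_{s\bar z},\gamma_{s\bar s}$. The pull-back is $\partial\db$-closed, which means that
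$$
\partial_s\partial_{\bar s}\gamma_{z\bar z}+\partial_z\partial_{\bar z}\gamma_{s\bar s}=2\re\,\partial_{\bar z}\partial_s\gamma_{z\bar s}.
$$
At $s=0$ we have $\gamma_{s\bar s}=|W|^2$ and $\partial_s\gamma_{z\bar s}=\partial_z|W|^2+\tau(W,u',\overline W)$. Therefore
$$
\partial_s\partial_{\bar s}\gamma_{z\bar z}\big|_{s=0}=\re\,\partial_{\bar z}\Big(\partial_z|W|^2+2\tau(W,u',\overline W)\Big).
$$
Stokes' theorem reads $\frac1\pi\int_{|z|<r}\partial_{\bar z}f\,dA=\mathrm M_r[zf]$. It gives
\begin{equation}\label{boundary}
\HH(W)=\lim_{r\to1}\re\,\mathrm M_r\Big[z\,\partial_z|W|^2+2z\,\tau(W,u',\overline W)\Big].
\end{equation}
If $W$ is replaced by $z^kW$, the expression in brackets is increased by $k|W|^2$ and then multiplied by $r^{2k}$. As $|V_i|=1$ on $\partial\D$, this proves \eqref{shift}.

Let $H$ be the Gram matrix of the frame. It tends to the identity uniformly as $|z|\to1$. Moreover, $|\partial_zH|$ and $|u'|$ are bounded in $L^2$ on the circles $|z|=r$, because $\tilde u$ and the $V_i$ lie in $\W^n$. As $|z|\to1$,
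\begin{align*}
\sum_i\partial_z|V_i|^2&=\partial_z\log\det H+o(1)\,|\partial_zH|,\\
\sum_i\tau(V_i,u',\overline{V_i})&=-\theta(u')+o(1)\,|u'|.
\end{align*}
The error terms do not contribute to \eqref{boundary}. Applying Stokes' theorem again,
$$
\sum_i\HH(V_i)=\lim_{r\to1}\frac1\pi\int_{|z|<r}\Big(\partial_z\partial_{\bar z}\log\det H-2\re\,\partial_{\bar z}\big(\theta(u')\big)\Big)dA.
$$
In local coordinates on $M$, $\det H$ is $\det g(u)$ times the squared modulus of a nowhere-zero holomorphic function. So the integrand is the right hand side of \eqref{flow} evaluated on $(u',\overline{u'})$. This proves \eqref{heat_eq}.
\end{proof}

\section{Singularities via holomorphic discs.}

By a \emph{coordinate ball} we mean an open set $B\subset M$ together with a holomorphic chart, defined near $\overline B$, which identifies $B$ with the unit ball of $\C^n$. Points of $TM|_{\overline B}$ are written $(x,\xi)$, or simply $\xi$. The symbols $|\cdot|$ and $\langle\cdot,\cdot\rangle$ without a subscript now refer to the Euclidean structure of the chart. We put
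$$
\phi(x)=1-|x|^2.
$$

\subsection{Interlude.}

\subsubsection{Minimal discs.}
Let $b$ be a smooth function on $TB$, and let $u$ be a disc centred in $B$, with $u'(0)=(x,\xi)$. We say that $u$ is \emph{$b$-minimal at time $t$} if
$$
S_t(v)-b(v'(0))\ge S_t(u)-b(u'(0))
$$
for all discs $v$ with $v'(0)$ in some neighbourhood of $u'(0)$. Taking $v=u_r$ gives $S_t(u)-S_t(u_r)\le b(x,\xi)-b(x,r\xi)$ for $r$ near $1$. Hence a $b$-minimal disc is regular, and
\begin{equation}\label{dilation}
L(u)\le\tfrac12\,\partial_r\,b(x,r\xi)\big|_{r=1}.
\end{equation}
In particular, Proposition \ref{heat} applies to it. We now bound $\partial_tS_t(u)$ from below for two choices of $b$.

\begin{lem}\label{large_lem}
Let $b=a\,\phi(x)\,\kappa(|\xi|)$, where $a>0$ and $\kappa$ is smooth, non-decreasing and zero near $0$. If $u$ is $b$-minimal at time $t$, then $\partial_tS_t(u)\ge-(n+1)$.
\end{lem}

\begin{proof}
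After a constant unitary change of the boundary unitary frame, we may assume that $\langle V_i(0),\xi\rangle=0$ for $i\ge2$. The variation in the direction $z^2V_1$ does not change $u'(0)$, so $\HH(z^2V_1)\ge0$. For $i\ge2$, the variation in the direction $zV_i$ fixes $x$ and does not decrease $|\xi|$. So it does not decrease $b$, and by minimality it does not decrease $S_t$. Thus $\HH(zV_i)\ge0$. By \eqref{shift}, $\HH(V_1)\ge-2$ and $\HH(V_i)\ge-1$ for $i\ge2$. The result follows from \eqref{heat_eq}.
\end{proof}

For the second choice, put $m=2n+4$ and
\begin{equation}\label{F_def}
N=\frac{m|\xi|^2}{\phi^2},\qquad F=\phi^m\big((1+N)^{n+1}-1\big).
\end{equation}
Expanding, we have
$$
F=\sum_{k=1}^{n+1}F_k,\qquad F_k=\binom{n+1}{k}m^k\,\phi^{m-2k}\,|\xi|^{2k}.
$$
So $F$ is smooth on $TM|_{\overline B}$ and vanishes over $\partial B$.

\begin{lem}\label{small_lem}
Let $b=\delta F$ with $\delta>0$. If $u$ is $b$-minimal at time $t$ and $\xi\ne0$, then
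$$
\partial_tS_t(u)\ge\frac N{1+N},
$$
where $N$ is evaluated at $u'(0)$.
\end{lem}

\begin{proof}
Write $b_k=\delta F_k$. Let $\Lev(X,Y)$ be the Levi form of $b$ at $(x,\xi)$, evaluated on the vector with components $X$ along $x$ and $Y$ along $\xi$.

The function $\log|\xi|^2$ is plurisubharmonic, and the Levi form of $-\log\phi$ is at most $|X|^2/\phi^2$. The Levi form of $b_k$ is at least $b_k$ times that of $\log b_k$. Hence $\Lev(X,Y)\ge-m\,b\,|X|^2/\phi^2$. Also, the Levi form of $|\xi|^{2k}$ in the direction $X$ is at least $|\xi|^{2k-2}|X|^2$, so $\Lev(0,X)\ge b\,|X|^2/|\xi|^2$. Together these give
\begin{equation}\label{levi}
\Lev(X,Y)\ge-N\,\Lev(0,X)\qquad\text{for all }X,Y.
\end{equation}

Choose the boundary unitary frame so that $\xi=cV_1(0)$ with $c>0$, and write $h_i=\HH(V_i)$. Apply minimality to the variations in the directions $zV_i$ and $V_i$. By \eqref{shift} and \eqref{levi},
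$$
h_i+1\ge\Lev(0,V_i(0)),\qquad h_i\ge-N\,\Lev(0,V_i(0)).
$$
Therefore $h_i\ge-N(h_i+1)$, that is,
\begin{equation}\label{others}
h_i\ge-\frac N{1+N}.
\end{equation}

For $i=1$ we can do better. We have $\Lev(0,\xi)=\sum_kk^2b_k$, while \eqref{length} and \eqref{dilation} give $c^2\le L(u)\le\sum_kkb_k$. Hence
$$
h_1+1\ge\frac{\Lev(0,\xi)}{c^2}\ge\frac{\sum_kk^2b_k}{\sum_kkb_k}=1+\frac{nN}{1+N}.
$$
The last equality follows by applying $N\partial_N$ once and twice to $(1+N)^{n+1}$. Add this to the inequalities \eqref{others} for $i=2,\dots,n$ and use \eqref{heat_eq}.
\end{proof}

\subsubsection{Bubbles.}
A minimizing sequence of discs might bubble at the centre. The next lemma shows that, for the first barrier, a bubble is never optimal.

\begin{lem}\label{bubble}
Let $C$ be a rational curve through $y\in B$, and let $a,R>0$ and $t<T$. There is a disc $u$ centred in $B$ with $|u'(0)|=R$ and
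$$
S_t(u)-a\,\phi(u(0))<a_t(C)-a\,\phi(y).
$$
\end{lem}

\begin{proof}
Let $f:\PP^1\to C$ be the normalization, chosen so that $f(0)=y$ and $f$ is an immersion at $\infty$. For small $z_0\ne0$ we have $f'(z_0)\neq 0$. Put
$$
u(z)=f(z_0+\varrho z),\qquad\varrho=R/|f'(z_0)|.
$$
Note that $\varrho$ stays away from $0$ as $z_0\to0$. The region $\{|z|>\varrho+1\}$ of $\PP^1$ is not covered, and its area is at least a constant multiple of $\varrho^{-2}$. So there is $c>0$, independent of $z_0$, such that
$$
S_t(u)\le a_t(C)-c\,|f'(z_0)|^2.
$$

The harmonic function $\re\langle f-y,y\rangle$ vanishes at $0$. We may therefore take $z_0\neq0$ arbitrarily small with $\re\langle f(z_0)-y,y\rangle\le0$. For such $z_0$,
$$
\phi(y)-\phi(f(z_0))\le|f(z_0)-y|^2=O\big(|z_0|^2\,|f'(z_0)|^2\big).
$$
When $z_0$ is small enough, the gain in area exceeds $a$ times this loss.
\end{proof}

\subsection{Main Theorem.}

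\subsubsection{Large discs.}

\begin{prop}\label{large}
Let $t_0<T$ and $a>0$. Suppose that $a_{t_0}(C)>a$ for every rational curve $C$ meeting $\overline B$. Then there is $R>0$ such that the following hold for all $t\in[t_0,T)$ and $x\in B$.
\begin{itemize}
\item[(i)] Every disc $u$ centred at $x$ with $|u'(0)|\ge R$ satisfies
$$S_t(u)\ge a\,\phi(x)-(n+1)(t-t_0).$$
\item[(ii)] Every rational curve $C$ through $x$ satisfies
$$a_t(C)\ge a\,\phi(x)-(n+1)(t-t_0).$$
\end{itemize}
\end{prop}

\begin{proof}
By (D2) and the hypothesis, there is $R$ such that every disc centred in $\overline B$ with $S_{t_0}(u)\le a$ has $|u'(0)|<R/2$. Let $\kappa$ be smooth and non-decreasing, equal to $0$ on $[0,R/2]$ and to $1$ on $[R,\infty)$. Put $b=a\,\phi(x)\kappa(|\xi|)$. Fix $\nu>n+1$ and $t_1\in(t_0,T)$. For $t\in[t_0,t_1]$ and discs $u$ centred in $\overline B$, define
$$
\Phi(u,t)=S_t(u)-b(u'(0))+\nu(t-t_0).
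$$
By the choice of $R$, we have $\Phi(\cdot,t_0)\ge0$. We claim that $\Phi\ge0$.

Suppose that $\mu=\inf\Phi<0$, and take a minimizing sequence $(u_k,t_k)$. The areas $S_{t_k}(u_k)$ are bounded. We may assume that they converge to some $A$, that $t_k\to t$ and that $u_k(0)\to y$. Since $b\le a\phi$,
$$
\mu\ge A-a\,\phi(y)+\nu(t-t_0).
$$
In particular $\phi(y)>0$, so $y\in B$. If there were a rational curve through $y$ with $a_t(C)\le A$, Lemma \ref{bubble} would give a disc $v$ with $\Phi(v,t)<\mu$, which is absurd. So the first alternative of (D2) holds, and the infimum is attained at some $(u,t)$ with $u(0)=y$.

We have $t>t_0$, and hence $\partial_t\Phi(u,t)\le0$. This says that $\partial_tS_t(u)\le-\nu$. But $u$ is $b$-minimal at time $t$, so this contradicts Lemma \ref{large_lem}. The claim is proved.

Letting $\nu\to n+1$ and $t_1\to T$ gives (i). Statement (ii) follows from (i) and Lemma \ref{bubble}.
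\end{proof}

\subsubsection{Small discs.}

\begin{prop}\label{small}
Let $t_0<T$ and $\epsilon,R>0$. Suppose that, for all $t\in[t_0,T)$,
\begin{itemize}
\item[(i)] every disc $u$ centred in $\overline B$ with $|u'(0)|\ge R$ has $S_t(u)\ge\epsilon$;
\item[(ii)] every rational curve $C$ meeting $\overline B$ has $a_t(C)>\epsilon$.
\end{itemize}
Then there is $\delta>0$ such that $|\xi|^2_{g_t}\ge\delta\,\phi(x)^{m-2}|\xi|^2$ for all $(x,\xi)\in TB$ and $t\in[t_0,T)$.
\end{prop}

\begin{proof}
On $\{|\xi|\le R\}$, the function $F$ of \eqref{F_def} is bounded by a constant multiple of $|\xi|^2$. By (D1), we can choose $\delta>0$ so small that $b=\delta F$ has two properties: $b<\epsilon$ on $\{|\xi|\le R\}$, and $S_{t_0}(u)\ge b(u'(0))$ for every disc centred in $\overline B$ with $|u'(0)|\le R$. Fix $t_1\in(t_0,T)$. For $t\in[t_0,t_1]$ and discs $u$ centred in $\overline B$, define
$$
\Phi(u,t)=S_t(u)-\min\{b(u'(0)),\epsilon\}.
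$$
By (i), $\Phi\ge0$ whenever $|u'(0)|\ge R$. Hence also $\Phi(\cdot,t_0)\ge0$.

Suppose that $\inf\Phi<0$. Along a minimizing sequence the areas are eventually less than $\epsilon$, so (ii) excludes the second alternative of (D2). The infimum is therefore attained at some $(u,t)$, with $t>t_0$. Write $u'(0)=(x,\xi)$. As $\Phi(u,t)<0$, we have $|\xi|<R$ and $b(x,\xi)>0$. So $x\in B$, $\xi\ne0$, and $u$ is $b$-minimal at time $t$. Lemma \ref{small_lem} gives $\partial_tS_t(u)>0$, whereas minimality in time gives $\partial_tS_t(u)\le0$. This contradiction shows that $\Phi\ge0$.

Now apply the inequality $\Phi\ge0$ to the discs $z\mapsto x+rz\xi$, divide by $r^2$ and let $r\to0$. We obtain $|\xi|^2_{g_t}\ge\delta F_1(x,\xi)\geq\delta\,\phi^{m-2}|\xi|^2$. Since $\delta$ does not depend on $t_1$, the proof is complete.
\end{proof}

\subsubsection{The degeneration locus.}

\begin{dfn}
Suppose that $T<\infty$. The \emph{degeneration locus} $Z$ is the set of points of $M$ having no neighbourhood on which $g_t\ge\delta g_0$ for some $\delta>0$ and all $t\in[0,T)$. A compact curve $C$ is \emph{null} if $a_T(C)=0$.
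\end{dfn}

\begin{thm}\label{main}
Let $\omega_t$, $t\in[0,T)$, be a maximal solution of the pluriclosed flow on a compact complex manifold of dimension $n$, with $T<\infty$. Then $Z$ is a non-empty analytic subset of $M$. It contains every null curve, and it is the union of the null rational curves $C$ with $1\le c_1\cdot C\le n+1$.
\end{thm}

\begin{proof}
If $Z$ were empty, the compactness of $M$ would give a global lower bound for $g_t$, contradicting Proposition \ref{continue}. If a curve passes through a point outside $Z$, its area stays bounded below, so it is not null. Thus $Z$ contains every null curve.

Let $x\in Z$ and $t_0<T$. We claim that some rational curve $C$ through $x$ satisfies
\begin{equation}\label{small_curve}
a_{t_0}(C)\le(n+1)(T-t_0).
\end{equation}
Suppose not. By (D3), there are a number $a>(n+1)(T-t_0)$ and a coordinate ball $B$ centred at $x$ such that $a_{t_0}(C)>a$ for every rational curve meeting $\overline B$. On the closure of a smaller concentric ball $B'$, we have
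$$
a\,\phi-(n+1)(T-t_0)\ge2\epsilon
$$
for some $\epsilon>0$. By Proposition \ref{large}, the hypotheses of Proposition \ref{small} hold on $B'$, with the chart rescaled. Hence $g_t$ is bounded below near $x$ for $t\in[t_0,T)$, and so for all $t\in[0,T)$. This contradicts $x\in Z$ and proves the claim.

Choose times $t_k\to T$ and rational curves $C_k$ through $x$ satisfying \eqref{small_curve} at time $t_k$. By \eqref{affine},
$$
a_{t_k}(C_k)=a_T(C_k)+(T-t_k)\,c_1\cdot C_k.
$$
Since $a_T(C_k)\ge0$, it follows that $c_1\cdot C_k\le n+1$. Therefore
$$
a_0(C_k)=a_{t_k}(C_k)+t_k\,c_1\cdot C_k\le(n+1)T.
$$
This bounds $|c_1\cdot C_k|$ as well, so $a_T(C_k)\to0$. By (D3), a subsequence converges to a sum of rational curves, one of which, say $C$, contains $x$. The function $a_T$ vanishes on the sum and is non-negative on each component. So $C$ is null. Moreover,
$$
0<T\,c_1\cdot C=a_0(C)\le(n+1)T.
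$$
This proves \eqref{intro_eq}.

It remains to show that $Z$ is analytic. Let $\mathcal C$ be the Barlet space of compact $1$-cycles of $M$. The integral of a smooth $\partial\db$-closed real $(1,1)$-form is a continuous function on $\mathcal C$, and both it and its negative are plurisubharmonic \cite{barlet}. This applies to $a_T$. As $a_T\ge0$, the maximum principle shows that $\{a_T=0\}$ is a union of connected components of $\mathcal C$. On these components $a_0$ is $T$ times an integer, so it is locally constant. Hence
$$
\mathcal C_0=\{a_T=0,\ a_0\le(n+1)T\}
$$
is open and closed in $\mathcal C$, and it is compact by Bishop's theorem. By Remmert's proper mapping theorem, the union of the supports of the cycles in $\mathcal C_0$ is analytic. We have just seen that this union is $Z$.
\end{proof}

\begin{cor}[The Streets--Tian conjecture]\label{conj}
Formula \eqref{intro_eq2} holds for every pluriclosed metric on a compact complex manifold, with $\inf\emptyset=\infty$. In particular, the flow exists for all time if and only if $c_1\cdot C\le0$ for every rational curve $C$.
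\end{cor}

\begin{proof}
Let $T'$ be the infimum in \eqref{intro_eq2}. For $t<T^*$, the class $[\omega_0]-2\pi t\,c_1$ contains a metric, so $a_0(C)>t\,c_1\cdot C$ for every curve. Hence $T\le T^*\le T'$. If $T<\infty$, Theorem \ref{main} gives a rational curve with $a_0(C)=T\,c_1\cdot C>0$, so $T'\le T$.
\end{proof}

\begin{rem}
The bound $n+1$ is attained on $\PP^n$. Note also that Theorem \ref{main} concerns lower bounds for the metric. For K\"ahler initial data the flow converges smoothly outside the singular set \cite{ct}. We do not prove this for general pluriclosed data, where it would require a local upper bound as well.
\end{rem}

\section{Applications.}

\subsection{Generalized K\"ahler--Ricci flow.}

A generalized K\"ahler structure is a pair of commuting generalized complex structures whose product defines a positive metric. By \cite{gualtieri}, it is equivalent to a Riemannian metric $g$ and two orthogonal complex structures $I$ and $J$ such that $H=d^c_I\omega_I=-d^c_J\omega_J$ is closed. Thus $\omega_I$ and $\omega_J$ are pluriclosed. The structures $I$ and $J$ are parallel for the two metric connections with skew torsion $\pm H$.

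Run the pluriclosed flow on $(M,I)$ and on $(M,J)$. Pull each solution back by the diffeomorphisms generated by the appropriate constant multiple of its Lee vector field. Streets and Tian \cite{st_gk} proved that, as long as both flows exist, one obtains the same pair $(g_t,H_t)$ in the two cases, and that the resulting family $(g_t,I_t,J_t)$ is generalized K\"ahler. This family is the \emph{generalized K\"ahler--Ricci flow}. We normalize its time as in \eqref{flow}.

\begin{thm}\label{gk}
On a compact generalized K\"ahler manifold, the maximal existence time of the generalized K\"ahler--Ricci flow is given by \eqref{intro_eq2}, computed from either $(I,\omega_I)$ or $(J,\omega_J)$. In particular, $(M,I)$ contains a rational curve with $c_1\cdot C>0$ if and only if $(M,J)$ does.
\end{thm}

\begin{proof}
Let $T_I$ and $T_J$ be the maximal times of the two pluriclosed flows. By Corollary \ref{conj}, it is enough to show that they are equal. Suppose that $T_J<T_I$. Then $(g_t,H_t)$ is smooth on $[0,T_J]$. For $t<T_J$, the structure $J_t$ is $g_t$-orthogonal and parallel for a connection built from $g_t$ and $H_t$. So $J_t$ is bounded in every $C^k$ norm, and the same is true of its Lee vector field. The diffeomorphisms relating $g_t$ to the flow on $(M,J)$ are therefore uniformly bi-Lipschitz on $[0,T_J)$. Thus the metrics of that flow are bounded below, which contradicts Proposition \ref{continue}. The other case is symmetric.
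\end{proof}

\begin{cor}\label{gcy}
Suppose that the pure spinor line bundles $U_1$ and $U_2$ of a compact generalized K\"ahler manifold have vanishing real Chern classes. Then the generalized K\"ahler--Ricci flow exists for all time. This applies, in particular, when both generalized complex structures are generalized Calabi--Yau.
\end{cor}

\begin{proof}
In real cohomology, $c_1(U_1)+c_1(U_2)=\pm\,c_1(M,I)$ (see \cite{gualtieri}). So $c_1(M,I)\cdot C=0$ for every curve, and Theorem \ref{gk} applies.
\end{proof}

Global existence was proved in \cite{afsu} when both spinor line bundles have nowhere-zero closed sections and $(M,I)$ is K\"ahler. Corollary \ref{gcy} needs only a topological condition, and $[H]$ may be non-zero. For a structure obtained by reduction, the Chern classes in question can be computed from the data upstairs by the formula of \cite[\S4.1]{drummond}.

\subsection{Hyperbolic manifolds.}

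The second barrier also gives an estimate for large times. With it, we extend the theorem of \cite{openai} from K\"ahler to pluriclosed manifolds, and hence to generalized K\"ahler manifolds. We use the recent theorem of S. Chen and F. Zheng \cite{cz}: a compact complex manifold admits a K\"ahler metric if it carries a closed real $2$-form whose $(1,1)$-part is positive.

\begin{thm}\label{hyperbolic}
Let $M$ be a compact complex manifold with a pluriclosed metric $\omega_0$, and suppose that every holomorphic map $\C\to M$ is constant. Then the flow exists for all time, and $g_t\ge\delta\,t\,g_0$ for some $\delta>0$. Moreover, $M$ is projective and its canonical bundle is ample.
\end{thm}

\begin{proof}
There are no rational curves, so $T=\infty$ by Corollary \ref{conj}. Let $B$ be a coordinate ball. By Brody's lemma \cite{brody}, there is $R$ such that $|u'(0)|\le R$ for all discs centred in $\overline B$. On $\{|\xi|\le R\}$ we have
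$$
F\le(n+1)\,\phi^mN(1+N)^n\le(n+1)(1+mR^2)^{n+1}\,\frac N{1+N}.
$$
Choose $\delta>0$ with $\delta(n+1)(1+mR^2)^{n+1}<1$, and put
$$
\Phi(u,t)=S_t(u)-\delta\,t\,F(u'(0)).
$$
Suppose that $\Phi$ has a negative infimum for $t\in[0,t_1]$. By (D2), it is attained at some $(u,t)$. Then $t>0$, $u$ is centred in $B$, and $u'(0)\ne0$. Minimality in time gives $\partial_tS_t(u)\le\delta F<N/(1+N)$, which contradicts Lemma \ref{small_lem}. So $\Phi\ge0$ for all times. As in the proof of Proposition \ref{small}, we obtain $|\xi|^2_{g_t}\ge\delta\,t\,\phi^{m-2}|\xi|^2$. Covering $M$ by finitely many balls and decreasing $\delta$, we get $g_t\ge\delta\,t\,g_0$.

Let $\chi=i\,\partial\db\log\det g_0$, a closed form representing $-2\pi c_1$. By \eqref{flow}, there is a $(1,0)$-form $\alpha$, depending on $t$, such that
$$
t^{-1}(\omega_t-\omega_0)=\chi+\db\alpha+\partial\bar\alpha.
$$
For $t>1/\delta$ this form is positive. It is the $(1,1)$-part of the closed form $\chi+d(\alpha+\bar\alpha)$, so $M$ is K\"ahler by \cite{cz}. Choose a K\"ahler form $\eta_0$ with $\chi+\db\alpha+\partial\bar\alpha\ge\eta_0$. By Stokes' theorem,
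$$
\int_Y(\chi-\eta_0)\wedge\eta^{p-1}\ge0
$$
for every K\"ahler form $\eta$ and every irreducible analytic set $Y$ of dimension $p\geq1$. By the criterion of J.-P. Demailly and M. P\u aun \cite[Theorem 4.3]{dp}, these inequalities imply that $[\chi-\eta_0]$ is nef. Hence $[\chi]$ is a K\"ahler class, and Kodaira's embedding theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{afsu} V. Apostolov, X. Fu, J. Streets, Y. Ustinovskiy, \emph{The generalized K\"ahler Calabi--Yau problem}, arXiv:2211.09104.

\bibitem{barlet} D. Barlet, \emph{Convexit\'e de l'espace des cycles}, Bull. Soc. Math. France 106 (1978).

\bibitem{brody} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).

\bibitem{bcg} H. Bursztyn, G. Cavalcanti, M. Gualtieri, \emph{Reduction of Courant algebroids and generalized complex structures}, Adv. Math. 211 (2007).

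\bibitem{cao_horing} J. Cao, A. H\"oring, \emph{Rational curves on compact K\"ahler manifolds}, J. Differential Geom. 114 (2020).

\bibitem{cz} S. Chen, F. Zheng, \emph{The verification of the Streets--Tian conjecture}, arXiv:2612.28035. (This concerns the conjecture on Hermitian-symplectic manifolds, not the one on the flow.)

\bibitem{ct} T. Collins, V. Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).

\bibitem{dp} J.-P. Demailly, M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem{drummond} T. Drummond, \emph{Generalized reduction and pure spinors}, arXiv preprint, 2011.

\bibitem{forstneric} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

\bibitem{fsv} E. Fusi, J. Stanfield, L. Vezzoni, \emph{Long-time existence of the pluriclosed flow on some fibrations}, arXiv:2606.23540.

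\bibitem{gjs} M. Garcia-Fernandez, J. Jordan, J. Streets, \emph{Non-K\"ahler Calabi--Yau geometry and pluriclosed flow}, J. Math. Pures Appl. 177 (2023); arXiv:2106.13716.

\bibitem{bismut_flat} \emph{Global stability of the pluriclosed flow on compact Bismut flat manifolds}, arXiv:2612.39715.

\bibitem{gualtieri} M. Gualtieri, \emph{Generalized K\"ahler geometry}, Comm. Math. Phys. 331 (2014).

\bibitem{hamilton} R. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999).

\bibitem{hitchin} N. Hitchin, \emph{Generalized Calabi--Yau manifolds}, Q. J. Math. 54 (2003).

\bibitem{is} S. Ivashkovich, V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Int. Math. Res. Not. (2000).

\bibitem{js} J. Jordan, J. Streets, \emph{On a Calabi-type estimate for pluriclosed flow}, Adv. Math. 366 (2020); arXiv:1909.00808.

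\bibitem{lempert} L. Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109 (1981).

\bibitem{ms} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

\bibitem{openai} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, 2026, github.com/openai/math.

\bibitem{ou} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv preprint, 2025.

\bibitem{perelman} G. Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

\bibitem{siu_yau} Y.-T. Siu, S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980).

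\bibitem{streets_bi} J. Streets, \emph{Pluriclosed flow, Born--Infeld geometry, and rigidity results for generalized K\"ahler manifolds}, arXiv:1502.02584.

\bibitem{streets_k} J. Streets, \emph{Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.

\bibitem{st_pcf} J. Streets, G. Tian, \emph{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010); arXiv:0903.4418.

\bibitem{st_gk} J. Streets, G. Tian, \emph{Generalized K\"ahler geometry and the pluriclosed flow}, Nuclear Phys. B 858 (2012).

\bibitem{st_reg} J. Streets, G. Tian, \emph{Regularity results for pluriclosed flow}, Geom. Topol. 17 (2013); arXiv:1008.2794.

\bibitem{tian_zhang} G. Tian, Z. Zhang, \emph{On the K\"ahler--Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).

\bibitem{wm} N. Wiener, P. Masani, \emph{The prediction theory of multivariate stochastic processes, I}, Acta Math. 98 (1957).

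\end{thebibliography}

\end{document}
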